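\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
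\newcommand{\HS}{{\mathrm{HS}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\hSigma}{\widehat{\Sigma}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ul}[1]{\underline{#1}}

\title{Tracy-Widom at each edge under arbitrary linear dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider real symmetric $N\times N$ matrices whose entries are linear combinations of independent random variables, with an arbitrary mean and an arbitrary covariance of operator norm $O(1/N)$. No decay of correlations and no algebraic structure is assumed. We prove that the extremal eigenvalues at every regular edge of the spectrum have GOE Tracy-Widom fluctuations. This covers all Gaussian matrices with such a covariance, and the non-Gaussian ones in which each variable has third moment zero or enters with a coefficient of low rank. As consequences, we obtain Tracy-Widom limits for MANOVA estimators with general, non-commuting variance components, and for covariance estimators computed from data that are dependent across both samples and traits. The proof derives an optimal local law from complete positivity, and then verifies the loop equations that Bourgade and Huang showed to characterize the Airy process.
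\end{abstract}

\maketitle

\section{Introduction}

Let $A,A_1,\ldots,A_K\in\R^{N\times N}$ be deterministic and symmetric, let $\xi_1,\ldots,\xi_K$ be independent with mean 0 and variance 1, and set
\begin{equation}\label{eq:H}
H=A+W,\qquad W=\sum_{k=1}^K\xi_kA_k.
\end{equation}
Every symmetric matrix with jointly Gaussian entries has this form. So does the linearization of every quadratic estimator $\hSigma=Y'BY$ whose data $Y$ follow a linear model. The Tracy-Widom law \cite{TW96} has been established for many particular choices of the $A_k$, by arguments that use their particular structure. We show that an upper bound on the covariance of $W$ can replace all such structure.

\begin{theorem*}[Informal]
Suppose that the $N^2\times N^2$ covariance matrix of the entries of $H$ has operator norm $O(1/N)$. Suppose that each $\xi_k$ has bounded moments, and that $A_k$ has low rank whenever $\E[\xi_k^3]\neq0$. Then at any regular edge of the deterministic spectral law of $H$, the extremal eigenvalue $\lambda(H)$ satisfies
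\[\pm(\gamma N)^{2/3}(\lambda(H)-E_\circ)\overset{L}{\to}\mu_{TW},\]
where $\mu_{TW}$ is the GOE Tracy-Widom law and the center $E_\circ$ and scale $\gamma$ are explicit.
\end{theorem*}

The precise result, which includes the joint law of several eigenvalues, is Theorem \ref{thm:main}. Its version for covariance estimators is Theorem \ref{thm:cov}.

Two questions lead to this theorem. The first comes from quantitative genetics \cite{BM15}, where $p$ traits in $n$ related individuals are described by a random effects model with covariance components $\Sigma_1,\ldots,\Sigma_d\in\R^{p\times p}$. Each component is estimated by a MANOVA matrix $\hSigma=Y'BY$, usually with $B$ indefinite, and one asks which eigenvalues of $\hSigma$ are too large to be sampling error. Fan and Johnstone \cite{FJ22} proved a Tracy-Widom limit at each regular edge when every $\Sigma_r$ is a multiple of the identity. This hypothesis reduces $\hSigma$ to $X'TX$ for a matrix $X$ with independent entries. It is a severe one, since it forbids even environmental correlation between traits. For general components no such reduction exists. There, the limiting spectral law \cite{FJ19} and the locations of outliers \cite{FSW21} are known, and related sums of separable models have been analyzed on the global scale \cite{Dei26,HP26}. To our knowledge, the edge fluctuations have remained open.

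For sample covariance matrices, Tracy-Widom limits are known for independent samples with a common covariance \cite{Joh01,ElK07,LS16,KY17}, most recently assuming only concentration of quadratic forms \cite{CL26}. They are also known for a separable covariance and for independent entries with a variance profile \cite{Yan19,DY22}. Theorem \ref{thm:cov} allows the $np$ entries of $Y$ to have any well-conditioned covariance matrix.

The second question is which correlated Gaussian matrices belong to the Tracy-Widom class. The closest results are those of Alt, Erd\H{o}s, Kr\"uger and Schr\"oder \cite{AEKS20}, building on \cite{AEK19,EKS19}, and of Adhikari and Che \cite{AC19}. They require the correlations between entries to decay, or to satisfy related summability conditions. They also require a lower bound on the covariance, which fails for linearizations because these have deterministic blocks. In contrast, the theory of intrinsic freeness \cite{BBvH23,BvH24} controls the spectrum of \eqref{eq:H} through the operator norm of the covariance, with no structural assumption. It works on scales much larger than $N^{-2/3}$ and gives no limit law. We obtain the conclusion of the first theory under a hypothesis of the second kind. Along the way we prove an optimal local law for Gaussian matrices in the same generality, Theorem \ref{thm:local}, which is not restricted to edges.

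\begin{remark}
Some regularity of the edge is necessary, as the conclusion fails for a critical spike or for a direct sum of two independent GOE matrices. We do not treat skewed variables with coefficients of high rank. We also do not treat nonlinear dependence, forms of which are allowed in \cite{AEKS20,CL26}.
\end{remark}

\subsection{Strategy of proof}
The arguments of \cite{LS16,FJ22} deform the population covariance to that of a solvable model, keeping the edge regular on the way. We do not deform the covariance. For Gaussian $H$, we show directly that the eigenvalues near the edge satisfy the microscopic loop equations of the GOE. Such equations were used for random regular graphs in \cite{HMY24}. Bourgade and Huang proved in the recent preprint \cite{BH26} that they determine the limit, and we rely on their theorem.

The first step is the local law, in Section \ref{sec:local}. We use a characteristic flow, as in \cite{HL19,vSW19,EHR24}. The usual difficulty is to control the linear part of the drift, which involves a product of two resolvents. We observe that it is a completely positive map. The Schwarz inequality bounds it in a weighted operator norm, with exactly the constant needed for the optimal estimate.

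The second step, in Section \ref{sec:loop}, concerns two terms produced by integration by parts. They contract two resolvents with the covariance of $W$. For the GOE they are functions of the eigenvalues, but in general they are quartic forms in the eigenvectors. A decoupling lemma shows that, when tested against functions of the eigenvalues, both agree with their GOE counterparts up to one common constant. This is where the symmetry class is determined.

Section \ref{sec:compare} removes the Gaussian assumption by a self-consistent comparison in the manner of \cite{KY17}. Third moments contribute a term that need not be negligible, and we cancel it by moving the mean along the interpolation. Deterministic facts and the reduction for covariance estimators are in the appendices.

\section{Model and results}\label{sec:model}

We write $X'$ for the transpose, $\av{X}=N^{-1}\Tr X$, and $\Im X=(X-X^*)/2i$. The operator and Hilbert-Schmidt norms are $\|X\|$ and $\|X\|_\HS$. Scalars are identified with multiples of $\Id$, and inequalities between Hermitian matrices refer to the semidefinite order. For symmetric $X$, the eigenvalues are $\lambda_1(X)\geq\lambda_2(X)\geq\ldots$, and $n_+(X)$ of them are positive.

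\subsection{Deterministic spectral law}
We make two assumptions on \eqref{eq:H}. Neither restricts $A$.

\begin{assumption}\label{as:cov}
For a constant $C_0>0$ and all $X\in\C^{N\times N}$,
\[\E|\Tr WX|^2=\sum_k|\Tr A_kX|^2\leq C_0N^{-1}\|X\|_\HS^2.\]
\end{assumption}

\begin{assumption}\label{as:xi}
We have $K\leq N^{C_0}$. The $\xi_k$ are real and independent, with mean 0, variance 1, and $\E|\xi_k|^q\leq C_q$ for all $q\geq1$. For each $k$, either $\E[\xi_k^3]=0$ or $\rank A_k\leq(\log N)^{C_0}$.
\end{assumption}

We call $H$ Gaussian if the $\xi_k$ are standard normal. Define
\[\cS[X]=\E[WXW]=\sum_kA_kXA_k.\]
For $z\in\C^+$, the matrix Dyson equation
\begin{equation}\label{eq:MDE}
M^{-1}=A-z-\cS[M]
\end{equation}
has a unique solution $M(z)$ with $\Im M(z)>0$ \cite{HRS07}. By uniqueness $M(z)'=M(z)$. The function $\av{M(z)}$ is the Stieltjes transform of a probability measure $\mu_0$ \cite{AEK19}, the deterministic spectral law of $H$. All of these objects depend on $N$.

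\subsection{Edge regularity}
An edge is a point at which a real solution of \eqref{eq:MDE} becomes unstable. It is regular if this happens in a nondegenerate way.

\begin{definition}\label{def:regular}
Let $\tau>0$ be a constant. A point $E_*\in\R$ is a ($\tau$-){\bf regular edge} if \eqref{eq:MDE} has a real symmetric solution $M_*$ at $z=E_*$, and there is a real symmetric $Q$ such that the following hold for $P=M_*QM_*$ and $\cF[X]=\cS[M_*XM_*]$.
\begin{enumerate}[(a)]
\item (Boundedness) $\|M_*\|\leq\tau^{-1}$.
\item (Criticality) $\cF[Q]=Q$, $\av{P}=1$, and $Q\geq\tau$.
\item (Simplicity) $\|X-\cF[X]\|\geq\tau\|X\|$ for all $X\in\C^{N\times N}$ with $\av{PX}=0$.
\item (Curvature) $\sigma=\av{(M_*Q)^3}$ satisfies $|\sigma|\geq\tau$.
\end{enumerate}
It is a right edge if $\sigma<0$ and a left edge if $\sigma>0$. Its {\bf scale} is $\gamma=|\sigma|^{-1/2}$ and its {\bf index} is $j_*=n_+(M_*)$.
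\end{definition}

Conditions (a), (c) and (d) exclude critical spikes, direct sums and cusps, respectively. Condition (c) and the lower bound in (b) are automatic for a fixed point $Q\geq0$ if $\cS[X]\geq c\av{X}$ for all $X\geq0$, by Lemma \ref{lem:irreducible}. They are also automatic for the covariance estimators below. The map $H\mapsto-H$ exchanges left and right edges, so we state results for right edges. The following is proved in Appendix \ref{app:MDE}. Error terms are in operator norm, and $\sqrt\zeta$ is the principal branch.

\begin{proposition}\label{prop:edge}
Under Assumption \ref{as:cov}, let $E_*$ be a $\tau$-regular right edge. There is a constant $\delta>0$ with these properties.
\begin{enumerate}[(a)]
\item $M$ extends continuously to the points $z=E_*+\zeta\in\overline{\C^+}$ with $|\zeta|\leq2\delta$. There $\|\partial_zM\|\leq C|\zeta|^{-1/2}$,
\[M(z)=M_*+\gamma\sqrt{\zeta}\,P+O(|\zeta|),\qquad \Im M(z)=(\Im\sqrt\zeta)\big(\gamma P+O(|\zeta|^{1/2})\big).\]
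In particular, $\mu_0$ has no mass in $(E_*,E_*+2\delta)$, and its density is asymptotic to $(\gamma/\pi)\sqrt{E_*-x}$ as $x\uparrow E_*$.
\item If $V$ is real symmetric with $\|V\|\leq\delta$, then the model with mean $A+V$ has a $\tau/2$-regular right edge at $E_*+\av{PV}+O(\|V\|^2)$. Its index is $j_*$, and $M_*,P,\gamma$ change by $O(\|V\|)$.
\end{enumerate}
\end{proposition}

\subsection{Tracy-Widom fluctuations}
Let $\fa_1>\fa_2>\ldots$ be the Airy$_1$ point process, that is, the limit of $N^{2/3}(\lambda_i-2)$ for the GOE with limiting spectrum $[-2,2]$. The law of $\fa_1$ is $\mu_{TW}$. Limits are taken as $N\to\infty$ along any sequence of models for which the constants in the hypotheses are fixed.

\begin{theorem}\label{thm:main}
Under Assumptions \ref{as:cov} and \ref{as:xi}, let $E_*$ be a regular right edge with scale $\gamma$ and index $j_*$. Set
\begin{equation}\label{eq:shift}
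\cE=\sum_k\E[\xi_k^3]\,A_kM_*A_kM_*A_k,\qquad E_\circ=E_*+\av{P\cE}.
\end{equation}
Then for every fixed $m\geq1$,
\[\Big((\gamma N)^{2/3}\big(\lambda_{j_*+i}(H)-E_\circ\big)\Big)_{i=1}^m\overset{L}{\to}(\fa_1,\ldots,\fa_m).\]
The same holds with $\lambda_{j_*+i}(H)$ replaced by $\lambda_{j_*+i}(H+V_i)-\av{PV_i}$, for any deterministic real symmetric $V_1,\ldots,V_m$ of norm $O(N^{-2/3})$.
\end{theorem}

The correction $\av{P\cE}$ is $O(N^{-1/2})$, and it vanishes for Gaussian $H$. Nothing is assumed about the spectrum away from $E_*$, where there may be outliers or irregular edges.

\subsection{Covariance estimators}
Let $Y=\sum_k\xi_kY_k\in\R^{n\times p}$ for deterministic $Y_k$, let $B\in\R^{n\times n}$ be deterministic and symmetric, and let $\hSigma=Y'BY$.

\begin{assumption}\label{as:Y}
We have $n\leq C_0p$ and $\|B\|\leq C_0$. The covariance matrix of the $np$ entries of $\sqrt p\,Y$ has its eigenvalues in $[C_0^{-1},C_0]$. Assumption \ref{as:xi} holds with $Y_k,p$ in place of $A_k,N$.
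\end{assumption}

Projecting the columns of $Y$ onto the range of $B$ preserves this assumption, so we take $B$ invertible. No bound on $B^{-1}$ is needed. With $\Phi[X]=\E[YXY']$ and $\Phi^*[X]=\E[Y'XY]$, the Dyson equation for $\hSigma$ is the system
\begin{equation}\label{eq:system}
\Pi=-(z+\Phi^*[\Theta])^{-1},\qquad\Theta=-(B^{-1}+\Phi[\Pi])^{-1},
\end{equation}
in which $\Pi$ plays the role of $(\hSigma-z)^{-1}$. Its stability is governed by the map
\begin{equation}\label{eq:linearized}
(X_1,X_2)\mapsto\big(\Phi^*[\Theta X_2\Theta],\;\Phi[\Pi X_1\Pi]\big)
\end{equation}
on pairs of real symmetric matrices.

\begin{definition}\label{def:covregular}
Suppose that \eqref{eq:system} has a real symmetric solution at $z=E_*$ for which \eqref{eq:linearized} has a fixed point $Q_1,Q_2\geq0$, normalized by $\Tr\Pi Q_1\Pi=p$. Set
\[\hat\sigma=p^{-1}\Tr(\Pi Q_1)^3+p^{-1}\Tr(\Theta Q_2)^3.\]
Then $E_*$ is a {\bf regular edge of $\hSigma$} if $\|\Pi\|,\|\Theta\|\leq\tau^{-1}$ and $|\hat\sigma|\geq\tau$. It is a right edge if $\hat\sigma<0$. Its scale is $\hat\gamma=|\hat\sigma|^{-1/2}$ and its index is $\hat\jmath=n_+(\Pi)+n_+(\Theta)-n_+(-B)$.
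\end{definition}

\begin{theorem}\label{thm:cov}
Under Assumption \ref{as:Y}, let $E_*$ be a regular right edge of $\hSigma$. Then for every fixed $m\geq1$, as $p\to\infty$,
\[\Big((\hat\gamma p)^{2/3}\big(\lambda_{\hat\jmath+i}(\hSigma)-E_*\big)\Big)_{i=1}^m\overset{L}{\to}(\fa_1,\ldots,\fa_m).\]
\end{theorem}

We deduce this from Theorem \ref{thm:main} in Appendix \ref{app:cov}. Left edges are covered by $B\mapsto-B$.

If $Y$ has independent entries of variance $1/p$, then $\Pi$ is a scalar $m_*$ and $\Theta=-B(1+m_*B)^{-1}$. The fixed point exists when $m_*$ is a critical point of the function $z_0$ of \cite{FJ22}, and $-2\hat\sigma$ is its second derivative there. We recover the main theorem of \cite{FJ22}, including the case of non-Gaussian entries with a non-diagonal indefinite $B$, which was left open there.

Theorem \ref{thm:cov} also applies to multivariate moving averages whose spectral density matrix is bounded above and below. The coefficient matrices need not commute. One may take $(\log p)^C$ lags in general, and $p^C$ lags if the innovations have third moment zero.

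\subsection{Application to linear mixed models}
For a fixed number $d$ of random effects, consider
\begin{equation}\label{eq:mixed}
\sqrt p\,Y=\sum_{r=1}^dU_rX_r\Sigma_r^{1/2}.
\end{equation}
The $U_r\in\R^{n\times m_r}$ are incidence matrices. The entries of all the $X_r\in\R^{m_r\times p}$ are independent, with mean 0, variance 1 and bounded moments. Suppose that $n,m_r\leq Cp$, that $\|U_r\|,\|\Sigma_r\|,\|B\|\leq C$, and that the last effect is a residual error with $U_d=\Id$ and $\Sigma_d\geq c$. Each variable enters with a coefficient of rank at most one, and the covariance of $\sqrt p\,Y$ is $\sum_rU_rU_r'\otimes\Sigma_r$. So Assumption \ref{as:Y} holds, whether or not the design is balanced. Fixed effects annihilated by $B$ may be added.

In this model
\[\Phi[\Pi]=\sum_rp^{-1}\Tr(\Sigma_r\Pi)\,U_rU_r',\qquad\Phi^*[\Theta]=\sum_rp^{-1}\Tr(U_r'\Theta U_r)\,\Sigma_r.\]
Thus \eqref{eq:system} reduces to $2d$ scalar equations, as in \cite{FJ19}, and the fixed point of \eqref{eq:linearized} is a Perron vector of a matrix of size $2d$.

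For testing, the relevant edge is the rightmost one. For large real $z$, the system \eqref{eq:system} has a real symmetric solution with $\Pi\sim-1/z$ and $\Theta\to-B$. Continue it to the left for as long as \eqref{eq:linearized} has spectral radius less than 1, and let $(E_+,\infty)$ be the resulting maximal interval.

\begin{proposition}\label{prop:rightmost}
Suppose Assumption \ref{as:Y} holds and $p$ is large.
\begin{enumerate}[(a)]
\item If $\|\Pi\|,\|\Theta\|\leq C$ on $(E_+,\infty)$, then $E_+$ is a regular right edge of index 0. Hence
\[(\hat\gamma p)^{2/3}(\lambda_1(\hSigma)-E_+)\overset{L}{\to}\mu_{TW}.\]
\item In the model \eqref{eq:mixed}, the hypothesis of (a) follows from two conditions.
\begin{enumerate}[(i)]
\item The range of $B$ is an orthogonal sum of subspaces of dimension at least $cp$, on each of which $B$ and all $U_rU_r'$ act as scalars. Also $\lambda_1(B)\geq c$.
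\item There are a constant $a<2$ and a sequence $\eps_p\to0$ such that for every unit vector $b\in\R^d$ and $\eps\in[\eps_p,1]$, at least $c\eps^ap$ eigenvalues of $\sum_rb_r\Sigma_r$ are within $\eps$ of its largest one.
\end{enumerate}
\end{enumerate}
\end{proposition}

Condition (i) describes balanced designs such as the one-way layout with groups of bounded size. Condition (ii) excludes spikes and does not require the $\Sigma_r$ to commute. It holds, for example, when $\Sigma_r=\Sigma_r^0\otimes\Id$ for arbitrary fixed matrices $\Sigma_r^0$.

The constants $E_+$ and $\hat\gamma$ depend on the components $\Sigma_r$, which are unknown in practice. The joint convergence in Theorem \ref{thm:cov} shows that the ratio $(\lambda_1-\lambda_2)/(\lambda_2-\lambda_3)$, proposed for factor models in \cite{Ona09}, has a limit law free of these parameters. It therefore gives an asymptotically valid test for outlying eigenvalues of a MANOVA estimator, without sphericity.

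\section{Preliminaries and tools}\label{sec:tools}

Assumption \ref{as:cov} is in force from now on.

\subsection{Notation and stochastic domination}
Constants $C,c>0$ may depend on those in the hypotheses, and $a\asymp b$ means $cb\leq a\leq Cb$. We use the normalized Schatten norms $\|X\|_q=\av{|X|^q}^{1/q}$. They satisfy H\"older's inequality and $\|X\|_2\leq N^{1/2}\|X\|_1$. The letter $D$ denotes a deterministic complex matrix, with $\|D\|\leq C$ unless stated otherwise.

An event has overwhelming probability if, for each $q>0$ and large $N$, it fails with probability at most $N^{-q}$. We write $a\prec b$ or $a=O_\prec(b)$ if for each $\eps>0$ we have $|a|\leq N^\eps b$ with overwhelming probability, uniformly in all deterministic parameters. The variables below have moments that grow at most polynomially in $N$. So bounds $a\prec b$ with deterministic $b\geq N^{-C}$ can be passed to moments, summed over polynomially many terms, and integrated over parameters.

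\subsection{Bounds for the covariance}
The map $\cS$ preserves positivity, commutes with transposes and adjoints, and satisfies $\av{X\cS[Y]}=\av{\cS[X]Y}$.

\begin{lemma}\label{lem:S}
For all $X,Y\in\C^{N\times N}$, $a\in\C^K$, and unit vectors $\bx\in\C^N$:
\begin{enumerate}[(a)]
\item $\|\sum_ka_kA_k\|_\HS\leq CN^{-1/2}\|a\|$. In particular $\|A_k\|_\HS\leq CN^{-1/2}$ and $\Tr|A_k|\leq C$.
\item $\|\cS[X]\|\leq C\|X\|_1$. In particular $\sum_kA_k^2\leq C$ and $\sum_k\|XA_kY\|_2^2\leq C\|X\|_2^2\|Y\|_2^2$.
\item The eigenvalues $\varsigma_1,\ldots,\varsigma_{N^2}$ of the self-adjoint map $\cS$ satisfy $\sum_l\varsigma_l^2\leq C$.
\item $\sum_k\|\cS[XA_kY]\bx\|^2\leq CN^{-2}\|X\|^2\|Y\|_2^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the dual of Assumption \ref{as:cov}. For unit vectors, Cauchy-Schwarz and the assumption give $|\sum_k\bx^*A_k\bu\cdot\mathbf v^*A_k\by|\leq C_0/N$. The singular value decomposition of $X$ then gives (b). For (c), $\sum_l\varsigma_l^2=\sum_{j,k}(\Tr A_jA_k)^2\leq C_0\av{\sum_kA_k^2}$.

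For (d), we have $\be_i'\cS[XA_kY]\bx=\Tr(A_kY\cS[\bx\be_i']X)$. So the left side is at most
\[CN^{-1}\|X\|^2\sum_i\|Y\cS[\bx\be_i']\|_\HS^2.\]
A row $\by'$ of $Y$ contributes $\|\sum_k(\by'A_k\bx)A_k\|_\HS^2\leq CN^{-2}\|\by\|^2$ to the last sum.
\end{proof}

We will measure errors in the seminorm
\[\|X\|_\cS=\|\cS[X]\|+|\av X|\leq C\|X\|_1.\]
It is invariant under transposition, so a bound on $\|XD\|_\cS$ for all $D$ also bounds $\|DX\|_\cS$ when $X'=X$.

\subsection{Resolvent identities}
Let $G=G(z)=(H-z)^{-1}$ with $z=E+i\eta$. Then $G'=G$ and $G^*G=\eta^{-1}\Im G$. For $\eta>0$, the matrix $\eta\Im G$ increases in $\eta$ and $\eta^{-1}\Im G$ decreases. The same holds for $\rho(z)=\av{\Im M(z)}$.

Let $\partial_k$ be the derivative in the direction $A_k$. For a matrix-valued function $X$ of $H$, write as in \cite{CES21}
\[\ul{WX}=WX-\sum_kA_k\partial_kX.\]
If $H$ is Gaussian and $\varphi$ is a linear functional that depends smoothly on $H$, integration by parts gives
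\begin{equation}\label{eq:IBP}
\E\,\varphi(\ul{WX})=\sum_k\E\,(\partial_k\varphi)(A_kX).
\end{equation}

Let $M$ be any solution of \eqref{eq:MDE} at a point $\tilde z$, so that $H-z=M^{-1}+\cS[M]+W-(z-\tilde z)$. Put $\Delta=G-M$. From $(H-z)G=\Id$ and $\ul{WG}=WG+\cS[G]G$ we obtain
\begin{equation}\label{eq:oneG}
\Delta-M\cS[\Delta]M=M\big(\cS[\Delta]\Delta+(z-\tilde z)G-\ul{WG}\big).
\end{equation}
Similarly, let $G_j=G(z_j)$, $\Delta_j=G_j-M$, and $X=G_1DG_2$. Then $\partial_kX=-G_1A_kX-XA_kG_2$ and $(H-z_1)X=DG_2$, which give
\begin{equation}\label{eq:twoG}
X=M\big(DG_2+(\cS[\Delta_1]+z_1-\tilde z)X+\cS[X]G_2-\ul{WX}\big).
\end{equation}

\subsection{Gaussian inequalities}
Meyer's inequality \cite[Proposition 1.5.4]{Nua06} states that for smooth functions $f_k$ of a standard Gaussian vector $\xi$ and for $q\geq1$,
\begin{equation}\label{eq:meyer}
\E\Big|\sum_k(\xi_kf_k-\partial_kf_k)\Big|^{2q}\leq C_q\,\E\Big(\sum_k|f_k|^2+\sum_{j,k}|\partial_jf_k|^2\Big)^q,
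\end{equation}
with $C_q$ independent of the dimension. We also use a standard matrix martingale bound, compare \cite{Tro11}.

\begin{lemma}\label{lem:martingale}
Let $X_t=\sum_k\int_0^tZ_k\,db_k$ for independent Brownian motions $b_k$ and adapted $N\times N$ matrices $Z_k$. Suppose that $\sum_kZ_kZ_k^*\leq v(t)$ and $\sum_kZ_k^*Z_k\leq v(t)$ for a deterministic $v$. Then $\sup_{u\leq t}\|X_u\|\prec(\int_0^tv)^{1/2}$.
\end{lemma}
\begin{proof}
Doubling the dimension, we may take $Z_k$ Hermitian. It\^o's formula and the inequality $|\Tr X^aZX^bZ|\leq\Tr X^{a+b}Z^2$, valid for even $a+b$, give $\frac{d}{dt}\E\Tr X_t^{2q}\leq q(2q-1)v(t)\,\E\Tr X_t^{2q-2}$. Hence $\E\Tr X_t^{2q}\leq C_qN(\int_0^tv)^q$. Apply Doob's inequality with $q$ large.
\end{proof}

\subsection{Characterization of the Airy process}
The following is a special case, with $\beta=1$, of \cite[Theorem 1.12]{BH26}.

\begin{theorem}[Bourgade and Huang]\label{thm:BH}
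For each $N$, let $x_1,\ldots,x_N$ be random real points, and let $s(w)=\sum_i(x_i-w)^{-1}+b_N$ with $b_N\in\R$ deterministic. Suppose that for every $m\geq0$,
\begin{equation}\label{eq:loop}
\E\bigg[\big(s(w)^2+\partial s(w)-w\big)\prod_{j=1}^ms(w_j)+2\sum_{j=1}^m\sum_i\frac{\prod_{l\neq j}s(w_l)}{(x_i-w)(x_i-w_j)^2}\bigg]
\end{equation}
tends to 0, uniformly for $w,w_1,\ldots,w_m$ in compact subsets of $\C\setminus\R$. Then $\sum_i\delta_{x_i}$ converges in law to $\sum_i\delta_{\fa_i}$ in the vague topology.
\end{theorem}

\section{The local law}\label{sec:local}

In this section and the next, $H$ is Gaussian.

\begin{theorem}\label{thm:local}
Fix $\eps>0$. Let $z=E+i\eta\in\C^+$, $M=M(z)$ and $\rho=\av{\Im M}$. Suppose that
\[\Im M\leq C\rho,\qquad\cS[\Im M]\geq c\rho,\qquad N\eta\rho\geq N^\eps.\]
Then for deterministic $D$ with $\|D\|\leq C$ and deterministic unit vectors $\bx,\by$,
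\[\|(G-M)D\|_\cS\prec\frac1{N\eta},\qquad\bx^*(G-M)\by\prec\sqrt{\frac{\rho}{N\eta}}.\]
\end{theorem}
\begin{proof}
By polarization and symmetry of $G-M$, we may take $\bx=\by$ real.

{\bf Step 1: The flow.} Let $R=\cS[\Im M]$, so that $c\rho\leq R\leq C\rho$. The imaginary part of \eqref{eq:MDE} gives $\|M\|\leq C/\rho$, and so $\rho\leq C$. For $t\in[0,1]$, set $r_t=1-t+\eta/\|R\|$. Then
\begin{equation}\label{eq:rt}
\rho r_1\asymp\eta,\qquad N\rho^2r_t\geq cN^\eps,\qquad r_0/r_1\leq CN.
\end{equation}
Let $W_t=\sum_kb_k(t)A_k$ for independent Brownian motions $b_k$, and define
\[G_t=\big(A+W_t-z-(1-t)\cS[M]\big)^{-1},\qquad\Delta_t=G_t-M.\]
Then $G_0=M$, and $G_1$ has the law of $G$. By It\^o's formula,
\begin{equation}\label{eq:ito}
d\Delta_t=-G_t\,dW_t\,G_t+G_t\cS[\Delta_t]G_t\,dt.
\end{equation}
Since $-\Im G_t^{-1}=\eta+(1-t)R\geq r_tR$, we have
\begin{equation}\label{eq:ward}
G_tRG_t^*\leq r_t^{-1}\Im G_t,\qquad G_t^*RG_t\leq r_t^{-1}\Im G_t.
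\end{equation}
Define $\|X\|_R=\|R^{-1/2}XR^{-1/2}\|\asymp\|X\|/\rho$ and $\ell_t=\|\cS[\Delta_t]\|_R$. Let $T$ be the first time at which $\ell_t=1/\log N$ or $|\av{\Delta_t}|+|\bx'\Delta_t\bx|=\rho$, with $T=1$ if there is none. For $t\leq T$, \eqref{eq:ward} gives
\begin{equation}\label{eq:stopped}
\|G_t\|\leq C/(\rho r_t),\qquad\|G_t\|_2^2+\|G_t\bx\|^2\leq C/r_t.
\end{equation}

{\bf Step 2: The martingale.} Let $\cM_t=\int_0^{t\wedge T}G_u\,dW_u\,G_u$. Apply Lemma \ref{lem:S}(d) to $Z_k=\cS[G_tA_kG_tD]$ and to its adjoint. This shows that $\cS[\cM_tD]$ satisfies the hypothesis of Lemma \ref{lem:martingale} with
\[v(t)=C/(N^2\rho^2r_t^3).\]
By Assumption \ref{as:cov}, the scalar $\av{\cM_tD}$ satisfies it with the same $v$, and $\bx'\cM_t\bx$ satisfies it with $v(t)=C/(Nr_t^2)$. A union bound over the dyadic ranges of $r_t$ gives, simultaneously for all $t$,
\begin{equation}\label{eq:mart}
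\|\cM_tD\|_\cS\prec\frac{1}{N\rho r_t},\qquad\bx'\cM_t\bx\prec\frac1{\sqrt{Nr_t}}.
\end{equation}

{\bf Step 3: The drift.} For any matrix $X$ and vectors $\bu,\mathbf v$, Cauchy-Schwarz gives
\begin{align*}
|\bu^*\cS[G_tXG_t]\mathbf v|&\leq\|X\|_R\sum_k\|R^{1/2}G_t^*A_k\bu\|\,\|R^{1/2}G_tA_k\mathbf v\|\\
&\leq\|X\|_R\,\big(\bu^*\cS[G_tRG_t^*]\bu\big)^{1/2}\big(\mathbf v^*\cS[G_t^*RG_t]\mathbf v\big)^{1/2}.
\end{align*}
By \eqref{eq:ward}, both matrices in the last line are at most $r_t^{-1}\cS[\Im G_t]\leq r_t^{-1}(1+\ell_t)R$. Therefore
\begin{equation}\label{eq:schwarz}
\|\cS[G_tXG_t]\|_R\leq\frac{1+\ell_t}{r_t}\,\|X\|_R.
\end{equation}
Apply $\cS$ to \eqref{eq:ito}, and use \eqref{eq:mart} and \eqref{eq:schwarz}. With $b=1+1/\log N$ and a random $a\prec1/(N\rho^2)$, we get
\[\ell_t\leq\frac{a}{r_t}+b\int_0^t\frac{\ell_u}{r_u}\,du\qquad(t\leq T).\]
By Gronwall's inequality and the last bound in \eqref{eq:rt},
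\[\ell_t\leq\frac a{r_t}+\int_0^t\frac{ab}{r_u^2}\Big(\frac{r_u}{r_t}\Big)^bdu\leq\frac{Ca\log N}{r_t}.\]
Thus $\ell_t\prec N^{-\eps}$ and $\|\cS[\Delta_t]\|\prec1/(N\rho r_t)$, simultaneously for $t\leq T$.

{\bf Step 4: Conclusion.} By Step 3 and \eqref{eq:stopped}, both $\|G_t\cS[\Delta_t]G_t\|_1$ and $\bx'G_t\cS[\Delta_t]G_t\bx$ are $O_\prec(1/(N\rho r_t^2))$. Integrating \eqref{eq:ito} gives, for $t\leq T$,
\[\|\Delta_tD\|_\cS\prec\frac1{N\rho r_t},\qquad\bx'\Delta_t\bx\prec\frac1{\sqrt{Nr_t}}.\]
This applies also with $D=\Id$, and both bounds are $O(N^{-\eps/2}\rho)$ by \eqref{eq:rt}. By continuity, $T=1$ with overwhelming probability. Now take $t=1$.
\end{proof}

For the rest of the paper, $E_*$ is a regular right edge. After decreasing $\delta$, Proposition \ref{prop:edge}(a) and $\cS[P]=Q\geq\tau$ show that for $z\in\C^+$ with $|z-E_*|\leq2\delta$ the first two hypotheses of Theorem \ref{thm:local} hold, and
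\begin{equation}\label{eq:rho}
\rho(z)\asymp\Im\sqrt{z-E_*},\qquad1+\|\partial_zM\|\leq C|z-E_*|^{-1/2}\leq C\rho/\eta.
\end{equation}

\begin{corollary}\label{cor:local}
Let $|E-E_*|\leq\delta$ and $N^{-1}\leq\eta\leq\delta$. With $\Delta=G(z)-M(z)$ and $\Psi^2=\rho/(N\eta)+(N\eta)^{-2}$,
\[\|\Delta D\|_\cS\prec\frac1{N\eta},\qquad\av{D\cS[\Delta]\Delta}\prec\Psi^2,\qquad\av\Delta\prec\frac{\Psi^2}{|z-E_*|^{1/2}}.\]
\end{corollary}
\begin{proof}
Along the line $E+iy$, \eqref{eq:rho} gives
\begin{equation}\label{eq:dy}
\|\partial_y\Delta\|_1\leq C\big(\av{\Im G}+\rho\big)/y.
\end{equation}
Fix $\eps>0$. The first bound is known if $N\eta\rho\geq N^\eps$. Otherwise, choose $\eta_1>\eta$ with $N\eta_1\rho(E+i\eta_1)=N^\eps$. By monotonicity and Theorem \ref{thm:local} at $\eta_1$, the right side of \eqref{eq:dy} is $O_\prec(N^{\eps}/(Ny^2))$ for $y\leq\eta_1$. Integrating from $\eta_1$ to $\eta$ proves the first bound, since $\eps$ is arbitrary.

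Next, by the first bound and \eqref{eq:dy},
\[\big|\partial_y\av{D\cS[\Delta]\Delta}\big|\leq C\|\partial_y\Delta\|_1\big(\|\Delta D\|_\cS+\|\Delta\|_\cS\big)\prec\frac{\rho(E+iy)}{Ny^2}+\frac1{N^2y^3}.\]
At $y=\delta$ we have $\av{D\cS[\Delta]\Delta}\prec N^{-1}\leq C\Psi^2$. Since $\rho(E+iy)/y$ is decreasing, integration over $[\eta,\delta]$ proves the second bound.

Finally, let $U=\Id+\cS[\partial_zM]$. Differentiating \eqref{eq:MDE} gives $\partial_zM=MUM$. So pairing \eqref{eq:oneG} with $U$, for $\tilde z=z$, yields
\[\av\Delta=\av{UM\cS[\Delta]\Delta}-\av{UM\ul{WG}},\qquad\|UM\|\leq C|z-E_*|^{-1/2}.\]
For $f_k=\av{DA_kG}$, Assumption \ref{as:cov} and Lemma \ref{lem:S}(b) give $\sum_k|f_k|^2\leq CN^{-2}\|G\|_2^2$ and $\sum_{j,k}|\partial_jf_k|^2\leq CN^{-2}\|G\|_2^4$. Since $1+\|G\|_2^2\prec N\Psi^2$, \eqref{eq:meyer} shows that $\av{D\ul{WG}}\prec\Psi^2$. This proves the third bound.
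\end{proof}

\begin{proposition}\label{prop:nooutliers}
For each small $\eps>0$, with overwhelming probability, $H$ has no eigenvalue in $[E_*+N^{-2/3+\eps},E_*+\delta]$ and exactly $j_*$ eigenvalues above this interval.
\end{proposition}
\begin{proof}
For $E=E_*+\kappa$ in the interval, take $\eta=N^{-1/2-\eps/4}\kappa^{1/4}$, as in \cite{FJ22}. Then $\rho\asymp\eta/\sqrt\kappa$, so $N\eta\rho\asymp N^{-\eps/2}$. Also $N\eta\sqrt\kappa\geq N^{\eps/2}$. The third bound of Corollary \ref{cor:local} gives $N\eta\av{\Im G}\prec N^{-\eps/2}$. An eigenvalue within $\eta$ of $E$ would force $N\eta\av{\Im G}\geq1/2$. A union bound over a grid of values of $E$ proves the first claim. The second is Lemma \ref{lem:index}.
\end{proof}

\section{Loop equations and the Gaussian case}\label{sec:loop}

Multiplying $H$ by $a>0$ leaves $P$ unchanged and multiplies $\sigma$ by $a^3$. So in this section we assume $\sigma=-1$, that is, $\gamma=1$. Define
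\[\psi=N^{-1/3},\qquad x_i=\psi^{-2}(\lambda_i(H)-E_*),\qquad s(w)=\psi^{-1}\av{G(E_*+\psi^2w)-M_*}.\]
Then $s$ has the form required in Theorem \ref{thm:BH}. For $\omega>0$, let
\[\bD_\omega=\{w\in\C:|w|\leq2N^\omega,\;|\Im w|\geq N^{-\omega}\}.\]

\begin{theorem}[Loop equations]\label{thm:loop}
For each $m\geq0$ there are $c,\eps_0>0$ such that \eqref{eq:loop} is $O(N^{-c})$, uniformly for $w,w_1,\ldots,w_m\in\bD_{\eps_0}$.
\end{theorem}

We will also need to know that the eigenvectors near the edge are distributed according to $P$. This is a weak form of the eigenstate thermalization of \cite{CES21}. Let $\bu_i$ be real orthonormal eigenvectors of $H$, and set
\[\nu_i=(1+x_i^2)^{-1},\qquad a_{ij}(D)=\bu_i'D\bu_j-\delta_{ij}\av{PD}.\]

\begin{lemma}\label{lem:ETH}
For any deterministic $D$, we have $\E\sum_{i,j}\nu_i\nu_j|a_{ij}(D)|^2\prec N^{-1/6}\|D\|_2^2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main} for Gaussian $H$]
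By Theorems \ref{thm:loop} and \ref{thm:BH}, the points $x_i$ converge vaguely to the Airy$_1$ process. To show that none escapes to $+\infty$, we use a moment argument of the kind in \cite{BMP22}.

Let $w=x+i$ with $1\leq x\leq N^\eps$, and write $s=s(w)$ and $h=s^2-w$. By linearity, the product in \eqref{eq:loop} may be replaced by $h\bar h^2$, which is a polynomial in $s(w)$ and $s(\bar w)$ with coefficients $O(N^{3\eps})$. We have $\sum_i|x_i-w|^{-3}\leq\sum_i|x_i-w|^{-2}=\Im s$. So for small $\eps$,
\[\E|h|^4\leq\E\big[|h|^3\Im s\big]+12\,\E\big[|h|^2|s|\Im s\big]+1.\]
Moreover,
\[|h|+1\geq|s-\sqrt x|\,|s+\sqrt x|\geq\max(|s|,\sqrt x)\,\Im s.\]
In particular $(\Im s)^2\leq|s|\Im s\leq|h|+1$, and it follows that $\E|h|^4\leq C$. A point $x_i\in[x,x+1]$ forces $\Im s\geq1/2$ and hence $|h|+1\geq\sqrt x/2$. This has probability at most $Cx^{-2}$. Summing over $x$, the interval $[L,N^\eps]$ contains a point with probability at most $C/L$. By Proposition \ref{prop:nooutliers}, exactly $j_*$ points exceed $N^\eps$. Together with vague convergence, this gives $(x_{j_*+1},\ldots,x_{j_*+m})\overset L\to(\fa_1,\ldots,\fa_m)$.

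Now let $\|V\|\leq C\psi^2$ and $j=j_*+i$. The function $t\mapsto\lambda_j(H+tV)$ is Lipschitz. For almost every $t\in[0,1]$, its derivative is $\bu'V\bu$ for a corresponding unit eigenvector $\bu$. By Proposition \ref{prop:edge}(b), Lemma \ref{lem:ETH} applies to $H+tV$, whose edge and matrix $P$ are within $O(\psi^2)$ of those of $H$. The sum in that lemma does not depend on the choice of eigenvectors. On the event $|x_j|\leq L$, the weight $\nu_j$ of $H+tV$ is bounded below by a constant depending on $L$. Integrating over $t$,
\[\E\Big[\mathbf 1\{|x_j|\leq L\}\,\big|\lambda_j(H+V)-\lambda_j(H)-\av{PV}\big|\Big]\prec N^{-1/12}\psi^2.\]
Since $x_j$ is tight, this proves the last statement of the theorem.
\end{proof}

It remains to prove Lemma \ref{lem:ETH} and Theorem \ref{thm:loop}.

\subsection{Resolvent bounds at the edge}
From here on $\Delta=G-M_*$. In this section, $a\lessdot b$ means $a\prec N^{C\omega}b$ for a constant $C$ independent of $\omega$.

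For $y\in[\psi^2,\delta]$, the number of eigenvalues within $y$ of $E_*$ is at most $2Ny\av{\Im G(E_*+iy)}\prec Ny^{3/2}$. A dyadic sum gives the first bound in
\begin{equation}\label{eq:weights}
\sum_i\nu_i^{3/4}\prec1,\qquad\sum_i\nu_i|\bu_i'\bx|^2\prec N^{-1}.
\end{equation}
The second holds for deterministic unit $\bx$. Its left side is $\eta\,\bx^*\Im G(E_*+i\eta)\bx$ at $\eta=\psi^2$, so it follows from monotonicity and Theorem \ref{thm:local} at $\eta=N^\eps\psi^2$.

For $w\in\bD_\omega$ we have $|x_i-w|^{-2}\leq CN^{4\omega}\nu_i$. With \eqref{eq:weights}, Corollary \ref{cor:local} and Proposition \ref{prop:edge}(a), this shows that at $z=E_*+\psi^2w$,
\begin{equation}\label{eq:micro}
\|\Delta D\|_\cS\prec N^\omega\psi,\qquad\|G\|_{3/2}\lessdot1,\qquad\|G\|_2^2\prec N^{2\omega}\psi^{-1},\qquad\|G\|\leq N^\omega\psi^{-2}.
\end{equation}
For $w=\pm i$, these bounds hold with $\omega=0$.

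\subsection{Eigenvector overlaps}
\begin{proof}[Proof of Lemma \ref{lem:ETH}]
We first show that the expectation is $O_\prec(\psi)$ when $\|D\|\leq1$. Subtracting a scalar from $D$, we may assume $\av{PD}=0$. The sum then equals $\psi\av{D^*(\Im G)D(\Im G)}$ with $G=G(E_*+i\psi^2)$. So it suffices to prove $\E\av{D^*X}\prec1$ for $X=G_1DG_2$ and $G_1,G_2\in\{G,G^*\}$.

Since $\av{P\cF[U]}=\av{PU}$ for all $U$, Definition \ref{def:regular}(c) shows that $1-\cF$ is invertible on $\{U:\av{PU}=0\}$. Choose $U$ with $U-\cF[U]=D^*$ and $\|U\|\leq C$. By \eqref{eq:twoG},
\begin{align*}
\av{D^*X}&=\big\langle U(X-M_*\cS[X]M_*)\big\rangle\\
&=\big\langle UM_*\big(DG_2+(\cS[\Delta_1]+z_1-E_*)X+\cS[X]\Delta_2-\ul{WX}\big)\big\rangle.
\end{align*}
The last term has mean 0 by \eqref{eq:IBP}. The third equals $\av{X\cS[\Delta_2UM_*]}$. Since $\|X\|_1\prec\psi^{-1}$, the first three terms are $O_\prec(1)$ by \eqref{eq:micro}.

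Now suppose only that $\|D\|_2\leq1$. Split the singular values of $D$ at a level $L$, so that $D=D_1+D_2$ with $\|D_1\|\leq L$ and $\|D_2\|_1\leq1/L$. Applying \eqref{eq:weights} to each rank-one term of $D_2$ and using the triangle inequality gives $(\E\sum\nu_i\nu_j|a_{ij}(D_2)|^2)^{1/2}\prec\|D_2\|_1$. The total is $O_\prec(L^2\psi+L^{-2})$. Take $L=\psi^{-1/4}$.
\end{proof}

We put this in the form that will be used. Define
\[D_*=QM_*,\qquad U_{ij}=N\bu_i\bu_j',\qquad R_{ij}(D)=\cS[(U_{ij}-\delta_{ij}P)D].\]
Lemma \ref{lem:S}(b) gives $\|R_{ij}(D)\|\leq C$. If $O_l$ are orthogonal eigenvectors of $\cS$ with $\|O_l\|_2=1$, then
\[\|R_{ij}(D)\|_2^2=\sum_l\varsigma_l^2\,|a_{ji}(DO_l^*)|^2.\]
Consider the bounded variables
\[r_{ij}=\|R_{ij}(\Id)\|_3+\|R_{ij}(D_*)\|_3+\|R_{ji}(D_*)\|_3+|a_{ij}(D_*Q)|.\]
Since $\|R\|_3^3\leq\|R\|\|R\|_2^2$, Lemmas \ref{lem:ETH} and \ref{lem:S}(c) give $\E\sum\nu_i\nu_jr_{ij}^5\prec N^{-1/6}$. By H\"older's inequality, $\E\sum_i\nu_ir_{ii}\leq(\E\sum_i\nu_i^2r_{ii}^5)^{1/5}(\E\sum_i\nu_i^{3/4})^{4/5}$, and the double sum is treated similarly. So \eqref{eq:weights} yields
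\begin{equation}\label{eq:overlap}
\E\Big[\sum_i\nu_ir_{ii}+\sum_{i,j}\nu_i\nu_jr_{ij}\Big]\prec N^{-1/30}.
\end{equation}

\subsection{Decoupling}
The covariance of $W$ enters the loop equations through two bilinear forms,
\[\cQ_1(X,Y)=\av{D_*\cS[X]Y},\qquad\cQ_2(X,Y)=\frac1N\sum_k\Tr(D_*A_kX)\Tr(A_kY).\]
By Lemma \ref{lem:S}(b) and Assumption \ref{as:cov},
\begin{equation}\label{eq:Qbounds}
|\cQ_1(X,Y)|\leq C\|X\|_1\|Y\|_1,\qquad|\cQ_2(X,Y)|\leq CN^{-1/2}\|X\|_2\|Y\|_1\leq C\|X\|_1\|Y\|_1.
\end{equation}
Also, $\cS[P]=Q$ gives
\begin{equation}\label{eq:sigma}
\cQ_1(P,P)=\av{PD_*Q}=\av{P\cS[PD_*]}=\sigma.
\end{equation}

\begin{lemma}[Decoupling]\label{lem:decoupling}
Let $X=\psi G_1G_2$ and $Y=\psi G_3G_4$, with resolvents evaluated at points of $E_*+\psi^2\bD_\omega$. Let $F$ be a product of a fixed number of factors $s(w)$ with $w\in\bD_\omega$. Write $a\approx b$ if $\E[F(a-b)]\lessdot N^{-1/30}$. Then
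\begin{gather*}
\cQ_1(X,P)\approx\cQ_1(P,X)\approx\sigma\av X,\\
\cQ_1(X,Y)\approx\sigma\av X\av Y+\sigma N^{-1}\av{XY},\qquad\cQ_2(X,Y)\approx2\sigma N^{-1}\av{XY}.
\end{gather*}
\end{lemma}
\begin{proof}
Write $X=\sum_i\alpha_iU_{ii}$ and $Y=\sum_j\beta_jU_{jj}$. Then $|\alpha_i|,|\beta_i|\leq CN^{4\omega}\nu_i$, and
\[\av X=\sum_i\alpha_i,\qquad N^{-1}\av{XY}=\sum_i\alpha_i\beta_i,\qquad|F|+\|X\|_1+\|Y\|_1\lessdot1.\]
We have $\cS[X]=\av XQ+\sum_i\alpha_iR_{ii}(\Id)$ and $\cQ_1(P,X)=\sigma\av X+\sum_i\alpha_ia_{ii}(D_*Q)$. So the first line of the lemma follows from \eqref{eq:overlap} and \eqref{eq:sigma}.

{\bf Step 1: Expansion of $X$.} Apply \eqref{eq:twoG} with $D=\psi\Id$ and $M=M_*$. By \eqref{eq:micro} and $\|RG_2\|_1\leq\|R\|_3\|G_2\|_{3/2}$,
\[\big\|X-\av XM_*QG_2+M_*\ul{WX}\big\|_1\lessdot\psi+\sum_i\nu_ir_{ii}.\]
Let $\cQ$ be either form. By \eqref{eq:Qbounds} and \eqref{eq:overlap},
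\[\cQ(X,Y)\approx\av X\cQ(M_*QG_2,Y)-\cQ(M_*\ul{WX},Y).\]
Since $\|M_*QG_2-P\|_\cS\lessdot\psi$, the first term for $\cQ_1$ is $\approx\av X\cQ_1(P,Y)\approx\sigma\av X\av Y$. For $\cQ_2$ it is $\lessdot N^{-1/2}\|G_2\|_2\lessdot\psi$.

{\bf Step 2: Integration by parts.} Apply \eqref{eq:IBP} to the second term, multiplied by $F$. The derivative falls on $F$ or on $Y$. By Assumption \ref{as:cov} and \eqref{eq:micro}, $\sum_k|\partial_ks(w)|^2\leq C\psi^4\|G^2\|_2^2\lessdot\psi^{-1}$. Lemma \ref{lem:S}(a) then gives $\|\sum_k(\partial_kF)A_k\|\lessdot\psi$. So the terms with $\partial_kF$ are negligible by \eqref{eq:Qbounds}, and
\begin{equation}\label{eq:afterIBP}
-\cQ(M_*\ul{WX},Y)\approx\sum_{i,j}\alpha_i\beta_j\sum_k\cQ\big(M_*A_kU_{ii},\;G_3A_kU_{jj}+U_{jj}A_kG_4\big).
\end{equation}

{\bf Step 3: The contractions.} Insert $U_{ii}=N\bu_i\bu_i'$ and use the symmetry of $G$ and $A_k$. This gives the exact identities
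\begin{align*}
\sum_k\cQ_1(M_*A_kU_{ii},U_{jj}A_kG)&=\sum_l(\bu_i'A_l\bu_j)\Tr\big(A_lM_*\cS[U_{ij}]GD_*\big),\\
\sum_k\cQ_1(M_*A_kU_{ii},GA_kU_{jj})&=\big\langle M_*\cS[U_{ij}]\,G\,\cS[U_{ij}D_*]\big\rangle,\\
\sum_k\cQ_2(M_*A_kU_{ii},GA_kU_{jj})&=\big\langle M_*\cS[U_{ij}]\,G\,\cS[U_{ji}D_*]\big\rangle.
\end{align*}
The form $\cQ_2$ is unchanged when its second argument is transposed. So the third identity also holds with $U_{jj}A_kG$ in place of $GA_kU_{jj}$.

By Cauchy-Schwarz and Assumption \ref{as:cov}, the first expression is at most $CN^{-1/2}\|G\|_2\lessdot\psi$. In the other two, we replace $U_{ij}$ and $U_{ji}$ by $\delta_{ij}P$. By H\"older's inequality the error is at most $Cr_{ij}\|G\|_{3/2}$, which is negligible by \eqref{eq:overlap}. What remains is $\delta_{ij}\av{M_*QG\,\cS[PD_*]}$, and
\[\av{M_*QG\,\cS[PD_*]}-\sigma\lessdot\psi\]
by \eqref{eq:micro} and \eqref{eq:sigma}. Thus the right side of \eqref{eq:afterIBP} is $\approx\sigma\sum_i\alpha_i\beta_i$ for $\cQ_1$, and $\approx2\sigma\sum_i\alpha_i\beta_i$ for $\cQ_2$.
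\end{proof}

\subsection{Proof of the loop equations}
\begin{proof}[Proof of Theorem \ref{thm:loop}]
Let $w,w_1,\ldots,w_m\in\bD_\eps$, where $\eps<\omega$ are chosen below. Let $G$ and $G_j$ be the resolvents at $z=E_*+\psi^2w$ and $E_*+\psi^2w_j$. Put $F=\prod_js(w_j)$, $F_j=\prod_{l\neq j}s(w_l)$, and $Y_j=\psi G_j^2$.

Pair \eqref{eq:oneG} with $Q$, for $M=M_*$. The left side vanishes because $\cS[P]=Q$. Hence
\[\cQ_1(\Delta,\Delta)+\psi^2w\av{D_*G}=\av{D_*\ul{WG}}.\]
Here $\av{D_*G}=1+O_\prec(N^\eps\psi)$. Multiply by $\psi^{-2}F$ and apply \eqref{eq:IBP}, using $\partial_ks(w_j)=-\psi^{-2}\av{A_kY_j}$. We obtain
\begin{equation}\label{eq:preloop}
\E\Big[F\big(\psi^{-2}\cQ_1(\Delta,\Delta)+w\big)+\sum_jF_j\,\psi^{-1}\cQ_2(G,Y_j)\Big]\prec N^{C\eps}\psi.
\end{equation}

Next we remove the eigenvalues far from the edge. Let $z_0=E_*+iN^\omega\psi^2$, $G_0=G(z_0)$, and $\Delta_0=G_0-M(z_0)$. By Corollary \ref{cor:local},
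\begin{equation}\label{eq:meso}
\|\Delta_0D\|_\cS\prec N^{-\omega}\psi,\qquad\cQ_1(\Delta_0,\Delta_0)\prec N^{-\omega/2}\psi^2,\qquad\|G_0\|_2\prec N^{-\omega/4}\psi^{-1/2}.
\end{equation}
Write $\Delta=\psi Z+\Delta_0$. By the resolvent identity and Proposition \ref{prop:edge}(a),
\[Z=aX+bP+O(N^\omega\psi),\qquad X=\psi GG_0,\quad a=w-iN^\omega,\quad b=\sqrt{iN^\omega},\]
where $aX=\psi^{-1}(G-G_0)$. By \eqref{eq:micro} and \eqref{eq:meso}, $\|Z\|_1\prec N^{3\omega/4+\eps}$ and $\|Y_j\|_1\prec N^{2\eps}$. Each of the following therefore holds with error $O_\prec(N^{-\omega/4+C\eps})$:
\begin{align*}
\psi^{-2}\cQ_1(\Delta,\Delta)&\simeq\cQ_1(aX+bP,aX+bP),&\av{aX+bP}&\simeq s(w),\\
\psi^{-1}\cQ_2(G,Y_j)&\simeq\cQ_2(aX,Y_j),&N^{-1}\av{(aX)^2}&\simeq\psi\av{G^2}=\partial s(w),
\end{align*}
\[N^{-1}\av{aXY_j}\simeq N^{-2}\Tr GG_j^2=\sum_i\frac1{(x_i-w)(x_i-w_j)^2}.\]
For the first relation, the cross terms are at most $C\psi^{-1}\|Z\|_1(\|\Delta_0\|_\cS+\|\Delta_0D_*\|_\cS)$. The second follows from the bound on $\av{\Delta_0}$. The last three follow from the bound on $\|G_0\|_2$, by \eqref{eq:Qbounds} and Cauchy-Schwarz.

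Insert these relations and Lemma \ref{lem:decoupling} into \eqref{eq:preloop}, and recall that $\sigma=-1$. This shows that \eqref{eq:loop} is $O_\prec(N^{-\omega/4+C\eps}+N^{-1/30+C\omega})$, with $C$ depending only on $m$. Choose $\omega$ small, and then $\eps=\eps_0$ small.
\end{proof}

\section{Resolvent comparison and proof of Theorem \ref{thm:main}}\label{sec:compare}

\subsection{The interpolation}
Now let the $\xi_k$ satisfy Assumption \ref{as:xi}, and let $g_k$ be independent standard Gaussians. With $\cE$ as in \eqref{eq:shift}, define for $\theta\in[0,1]$
\[H^\theta=A+(1-\theta^{3/2})\cE+\sum_k\big(\sqrt\theta\,\xi_k+\sqrt{1-\theta}\,g_k\big)A_k.\]
Then $H^1=H$, and $H^0$ is Gaussian. Lemma \ref{lem:S} gives $\|\cE\|\leq C\max_k\|A_k\|\,\|\sum_kA_k^2\|\leq CN^{-1/2}$. By Proposition \ref{prop:edge}(b), $H^0$ has a regular edge of index $j_*$ at $E_\circ+O(1/N)$, with $P$ and $\gamma$ changed by $O(N^{-1/2})$. So by Section \ref{sec:loop}, the conclusion of Theorem \ref{thm:main} holds with $H^0$ in place of $H$.

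For deterministic real symmetric $V$ with $\|V\|\leq CN^{-2/3}$, write in this section
\[G=G(\eta)=(H^\theta+V-E_\circ-i\eta)^{-1},\qquad\Delta=\Delta(\eta)=G(\eta)-M_*.\]
Let $\mathsf H(\eta,\ell)$ be the statement that
\[\bx'\Delta(y)\bx\prec\ell\sqrt y\]
uniformly in $y\in[\eta,1]$, in $\theta$ and $V$, and in deterministic real unit vectors $\bx$. Fix $L=N^{c_0}$, where $c_0>0$ is a sufficiently small absolute constant. If $N^{-2/3}/L\leq\eta\leq1$ and $\mathsf H(\eta,L^2)$ holds, we call the following statistics {\bf admissible}:
\begin{equation}\label{eq:admissible}
Z=\eta^{-1/2}\bx'\Delta(\eta)\bx,\qquad\text{and, if }\eta\leq N^{-2/3},\qquad Z=\Tr\arctan\frac{H^\theta+V-E_\circ}{\eta}.
\end{equation}

\begin{proposition}[Resolvent comparison]\label{prop:compare}
Let $f$ be a smooth real function of the real and imaginary parts of a fixed number of admissible statistics. Suppose that $f$ has polynomial growth and that $|\nabla^jf|\leq C_j(1+|f|)$ for all $j$. Then for large $N$,
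\[\Big|\frac{d}{d\theta}\E f\Big|\leq N^{-1/20}(1+\E|f|).\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $|\partial_y\,\bx'G(y)\bx|\leq y^{-1}\bx'\Im G(y)\bx$, and $y\Im G(y)$ is increasing. So for $y\leq\eta$,
\begin{equation}\label{eq:extend}
|\bx'(G(y)-G(\eta))\bx|\leq(\eta/y)\,\bx'\Im G(\eta)\bx.
\end{equation}
Thus $\mathsf H(\eta,1)$ implies $\mathsf H(\eta/L,L^2)$.

At $\theta=0$, Theorem \ref{thm:local} and Proposition \ref{prop:edge} give $\bx'\Delta(y)\bx\prec\sqrt y$ for $y\geq N^{-2/3+\eps}$; the bound is trivial when $y$ is of order one. By \eqref{eq:extend}, and since $\eps$ is arbitrary, it holds for $y\geq N^{-2/3}$. Suppose now that $\mathsf H(\eta,1)$ holds, as it does for $\eta=1$. For $y\geq\eta_1=\max(\eta/L,N^{-2/3})$, apply Proposition \ref{prop:compare} to $f=|y^{-1/2}\bx'\Delta(y)\bx|^{2q}$. Gronwall's inequality gives $\E f\prec1$ for all $\theta$ and every fixed integer $q$, which proves $\mathsf H(\eta_1,1)$. After a bounded number of steps we reach $\mathsf H(N^{-2/3},1)$, and hence also $\mathsf H(N^{-2/3}/L,L^2)$.

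We finish by comparing smoothed counting functions, as in \cite{EYY12}. The function
\[\vartheta(x)=\tfrac12+\tfrac1\pi\big(2\arctan x-\arctan(x/2)\big)\]
increases from 0 to 1 and satisfies $|\vartheta(x)-\mathbf 1\{x>0\}|\leq C|x|^{-3}$. Set
\[\eta=N^{-2/3}/L,\qquad l=N^{-2/3}/\sqrt L,\qquad\mathfrak X_i=\Tr\vartheta\big((H^\theta+V_i-E_\circ)/\eta\big).\]
In $\mathfrak X_i$, replace $\vartheta$ by the indicator for all eigenvalues at distance at least $l$ from $E_\circ$. The error is at most
\[C(\eta/l)^3\,Nl\av{\Im G(l)}\leq CL^{-3/2}N^{1/3}\av{\Im G(N^{-2/3})}\prec L^{-3/2}.\]
Let $\chi:\R\to[0,1]$ be smooth, with $\chi=1$ on $(-\infty,1/3]$ and $\chi=0$ on $[2/3,\infty)$. Let $p^\theta(t)$ be the probability that $\lambda_{j_*+i}(H^\theta+V_i)\leq E_\circ+t$ for all $i\leq m$. Then
\[p^\theta(-l)-o(1)\leq\E\prod_{i=1}^m\chi(\mathfrak X_i-j_*-i+1)\leq p^\theta(l)+o(1).\]
By Proposition \ref{prop:compare}, the middle term changes by $o(1)$ between $\theta=0$ and $\theta=1$. We may add scalars of size $O(N^{-2/3})$ to the $V_i$. Adding $\pm l$ gives $p^0(-2l)-o(1)\leq p^1(0)\leq p^0(2l)+o(1)$, and adding general scalars gives the same inequality at every point of the joint distribution function. Since $l=o(N^{-2/3})$ and the limit for $H^0$ has a continuous distribution function, the theorem follows.
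\end{proof}

\subsection{Derivative bounds}
Let $\cK=\{k:\E[\xi_k^3]\neq0\}$ and $\cE_k=A_kM_*A_kM_*A_k$. Write $\partial_X$ for the derivative with respect to $H^\theta$ in the direction $X$, so that $\partial_k=\partial_{A_k}$. Norms $\ell^q$ refer to the index $k$. In this section, $a\lessdot b$ means $a\prec L^Cb$ for an absolute constant $C$.

\begin{lemma}\label{lem:derivatives}
Every admissible $Z$ satisfies, for each fixed $r\geq1$,
\begin{equation}\label{eq:fourth}
\|\partial_k^rZ\|_{\ell^{\max(4/r,1)}}\lessdot N^{-1/12},
\end{equation}
and also
\begin{equation}\label{eq:third}
\|\partial_kZ\|_{\ell^3(\cK)}\lessdot N^{-1/18},\quad\|\partial_k^2Z\|_{\ell^{3/2}(\cK)}\lessdot1,\quad\|\partial_k^3Z-6\partial_{\cE_k}Z\|_{\ell^1(\cK)}\lessdot N^{-1/6}.
\end{equation}
\end{lemma}
\begin{proof}
We repeatedly interpolate between $\ell^q$ norms and use $\eta^{-1}\lessdot N^{2/3}$. For deterministic unit vectors, $\mathsf H(\eta,L^2)$ gives $\bx^*\Delta\by\lessdot\sqrt\eta$ and $\|G\bx\|^2+\|\Delta\bx\|^2\lessdot\eta^{-1/2}$. Expanding in an eigenbasis of $A_k$ and using Lemma \ref{lem:S}(a),
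\begin{equation}\label{eq:AkG}
\|A_k\Delta\bx\|^2\lessdot\eta/N,\qquad\|A_kG\|_\HS^2\lessdot N^{-1}\eta^{-1/2}\lessdot N^{-2/3}.
\end{equation}
For $k\in\cK$, the compression of $\Delta$ to the range of $A_k$ has norm $\lessdot\sqrt\eta$. This is the only use of the rank assumption.

{\bf Step 1: Three auxiliary sequences.} Define
\[h_k=\big\||G|^{1/2}A_k|G|^{1/2}\big\|_\HS,\qquad b_k=\Tr\big((\Im G)A_k|G|A_k\big),\qquad d_k=\big\||G|^{1/2}A_kG\bx\big\|^2.\]
Then $h_k\leq\|A_kG\|_\HS\leq1$ with overwhelming probability. We claim that
\begin{equation}\label{eq:hbd}
\|h\|_{\ell^4}\lessdot1,\qquad\|b\|_{\ell^2}\lessdot\eta^{1/4},\qquad\|d\|_{\ell^2}\lessdot N^{-1/2}.
\end{equation}
Let $\Gamma_y=\Im G(y)$ for the dyadic values $y=2^j\eta<1$, $j\geq0$, and let $\Gamma_1=\Id$. Then $|G|\leq C\sum_y\Gamma_y$, $\Im G\leq\Gamma_\eta$, and $\|\Gamma_y\|\leq1/y$. Also $\by^*\Gamma_y\by\lessdot\sqrt y$ for deterministic unit $\by$, so that $\|\cS[\Gamma_y]\|\lessdot\sqrt y$.

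For $y\leq v$, the sequence $\Tr\Gamma_yA_k\Gamma_vA_k$ has sum $\lessdot N\sqrt{yv}$. Its terms are at most $v^{-1}\Tr\Gamma_yA_k^2\lessdot\sqrt y/(Nv)$. So its squared $\ell^2$ norm is $\lessdot\sqrt y$, which proves the first two bounds.

For the third, write $G=M_*+\Delta$. The sequence $\|\Gamma_y^{1/2}A_kM_*\bx\|^2$ has sum $\lessdot1$ and terms $\lessdot1/N$. The sequence $\|\Gamma_y^{1/2}A_k\Delta\bx\|^2$ has sum $\lessdot\sqrt{y/\eta}$ and terms $\lessdot\eta/(Ny)$. Both have squared $\ell^2$ norm $\lessdot1/N$.

{\bf Step 2: The trace statistic.} Here $\eta\leq N^{-2/3}$, $\partial_XZ=\Im\Tr XG$, and
\[\partial_k^rZ=(-1)^{r-1}(r-1)!\,\Im\Tr(A_kG)^r.\]
For $r=1$, the squared $\ell^2$ norm is at most $C\|G\|_2^2\lessdot\eta^{-1/2}$, and each term is $\lessdot\sqrt\eta\Tr|A_k|\leq C\sqrt\eta$. So the $\ell^4$ norm is $\lessdot\eta^{1/8}$. For $r\geq2$, telescope $\Tr(A_kG)^r-\Tr(A_kG^*)^r$ into $r$ terms, each with one factor $\Im G$. This gives $|\partial_k^rZ|\leq C_rb_kh_k^{r-2}$. Now \eqref{eq:fourth} follows from \eqref{eq:hbd} and H\"older's inequality.

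For $k\in\cK$, expand $G=M_*+\Delta$. The term without $\Delta$ is real, so $\partial_k^rZ\lessdot\sqrt\eta\,\|A_k\|_\HS^r$ for $r=1,2$. For $r=3$, the terms linear in $\Delta$ sum to $6\partial_{\cE_k}Z$, and the remaining terms are $\lessdot\eta\|A_k\|_\HS^3$. Since $\sum_k\|A_k\|_\HS^3\leq CN^{1/2}$, this proves \eqref{eq:third}.

{\bf Step 3: The resolvent entry.} Here $\sqrt\eta\,\partial_k^rZ=(-1)^rr!\,\bx'G(A_kG)^r\bx$. For $r\geq2$ this is at most $C_rd_kh_k^{r-2}$ in absolute value. By \eqref{eq:hbd}, the norm in \eqref{eq:fourth} is then $\lessdot(N\eta)^{-1/2}\lessdot N^{-1/6}$. For $r=1$, write
\[\bx'GA_kG\bx=\bx'M_*A_k(M_*+2\Delta)\bx+\bx'\Delta A_k\Delta\bx.\]
By Assumption \ref{as:cov}, these two sequences have squared $\ell^2$ norms $\lessdot N^{-1}\eta^{-1/2}$ and $\lessdot(N\eta)^{-1}$. Their terms are $\lessdot N^{-1/2}$ and $\lessdot\eta\Tr|A_k|$. Recall that $\Tr|A_k|\leq C$ for all $k$, and note that $\Tr|A_k|\prec N^{-1/2}$ for $k\in\cK$. Hence
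\[\|\partial_kZ\|_{\ell^4}^4\lessdot N^{-2}\eta^{-5/2}+(N\eta)^{-1}\lessdot N^{-1/3},\qquad\|\partial_kZ\|_{\ell^3(\cK)}^3\lessdot N^{-3/2}\eta^{-2}\lessdot N^{-1/6}.\]

Finally let $e_k=\|A_kG\bx\|^2$, so that $\|e\|_{\ell^1}\lessdot\eta^{-1/2}$. The sequence $\|A_kM_*\bx\|^2$ has sum $O(1)$ and terms $O(1/N)$. The sequence $\|A_k\Delta\bx\|^2$ has sum $\lessdot\eta^{-1/2}$ and terms $\lessdot\eta/N$. So $\|e\|_{\ell^{3/2}}\lessdot N^{-1/3}$. For $k\in\cK$, compress the inner resolvents to the range of $A_k$. This gives
\[\sqrt\eta\,\partial_k^2Z\lessdot e_k\]
and
\[\sqrt\eta\,(\partial_k^3Z-6\partial_{\cE_k}Z)=-6\,\bx'GA_k(GA_kG-M_*A_kM_*)A_kG\bx\lessdot e_k\sqrt{\eta/N}.\]
These imply the last two bounds of \eqref{eq:third}.
\end{proof}

\subsection{Proof of resolvent comparison}
\begin{proof}[Proof of Proposition \ref{prop:compare}]
We use the cumulant expansion (see \cite{LP09}). For a variable $\xi$ with cumulants $\kappa_r$,
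\[\E[\xi\phi(\xi)]=\sum_{r=1}^{r_0}\frac{\kappa_r}{(r-1)!}\E\phi^{(r-1)}(\xi)+O\Big(\E\Big[(1+|\xi|)^{r_0+1}\sup_{|t|\leq|\xi|}|\phi^{(r_0)}(t)|\Big]\Big).\]
It is exact for polynomials of degree less than $r_0$, and the error bound follows from Taylor's theorem. Differentiate $\E f$ in $\theta$ and apply this to each $\xi_k$ and $g_k$. The terms with $r=2$ cancel, and
\begin{equation}\label{eq:cumulant}
\frac d{d\theta}\E f=\frac{\sqrt\theta}{4}\sum_{k\in\cK}\E[\xi_k^3]\,\E\big[\partial_k^3f-6\partial_{\cE_k}f\big]+\sum_{r=4}^{r_0}\sum_k\frac{\theta^{r/2-1}\kappa_r(\xi_k)}{2(r-1)!}\,\E\partial_k^rf+\text{error}.
\end{equation}
The term $6\partial_{\cE_k}f$ comes from the moving mean of $H^\theta$.

By the chain rule, $\partial_k^rf$ is a sum of derivatives of $f$ multiplied by products $\partial_k^{r_1}Z_1\cdots\partial_k^{r_j}Z_j$ with $r_1+\ldots+r_j=r$. Here each $Z_i$ is the real or imaginary part of an admissible statistic. For $r\geq4$, H\"older's inequality and \eqref{eq:fourth} bound the sum of such a product over $k$. For $r=3$, use \eqref{eq:third}, combining the term with $j=1$ with $6\partial_{\cE_k}f$. For small $c_0$, every such sum is $O_\prec(N^{-1/19})$. So the explicit terms of \eqref{eq:cumulant} are $o(N^{-1/20})(1+\E|f|)$.

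For the error, we must vary $\xi_k$ over an interval of length $O_\prec(1)$. By \eqref{eq:AkG} and a Neumann series, $\|A_kG\|\leq N^{-1/4}$ on this whole interval, with overwhelming probability. There we have $|\partial_k^rZ|\leq C_rN^{2-r/4}$. Taylor expansion of high order about the actual value of $\xi_k$, together with \eqref{eq:fourth}, also gives $\partial_k^rZ\prec N^{-1/13}$ on the interval. These two bounds imply $\partial_k^rZ\prec N^{-cr}$ for an absolute constant $c>0$. On the exceptional event, all terms are bounded by a fixed power of $N$. Since $K\leq N^{C_0}$ and $|f|\leq N^C$, the error is at most $N^{-1}$ when $r_0$ is large.
\end{proof}

\appendix

\section{Properties of the Dyson equation}\label{app:MDE}

The following Lyapunov-Schmidt reduction is a local version of the analysis of edges in \cite{AEK20}.

\begin{proof}[Proof of Proposition \ref{prop:edge}]
By Lemma \ref{lem:S}(b), $Q\leq C$, and so $\|P\|+|\sigma|\leq C$. For a small matrix $\Omega$, let
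\[M_\Omega=(M_*^{-1}-\Omega)^{-1}=\sum_{j\geq0}(M_*\Omega)^jM_*.\]
This solves \eqref{eq:MDE} with mean $A+V$ at $z=E_*+\zeta$ if and only if
\begin{equation}\label{eq:Omega}
(1-\cF)\Omega-\zeta=-V+\cS[M_*\Omega M_*\Omega M_\Omega].
\end{equation}
Write $\Omega=uQ+X$ with $u\in\C$ and $\av{PX}=0$. The left side is then $(1-\cF)X-\zeta$. By Definition \ref{def:regular}(c) and $\av P=1$, this is an invertible linear function of $(X,\zeta)$, with bounded inverse. The last term of \eqref{eq:Omega} is $O(\|\Omega\|^2)$, with derivative $O(\|\Omega\|)$.

By the contraction principle, for $(u,V)$ in a ball of constant radius there is a solution $X(u,V)$, $\zeta(u,V)$ of size $O(|u|^2+\|V\|)$. It is analytic, and it is real and symmetric when $u$ is real and $V$ is real symmetric. Pairing \eqref{eq:Omega} with $P$ gives
\begin{equation}\label{eq:zeta}
\zeta=\av{PV}-\av{QM_*\Omega M_*\Omega M_\Omega}=\av{PV}-\sigma u^2+O\big(|u|^3+|u|\|V\|+\|V\|^2\big).
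\end{equation}

Let $V=0$. Then \eqref{eq:zeta} is solved by an analytic function $u=\gamma\sqrt\zeta+O(|\zeta|)$ of $\sqrt\zeta$ with real coefficients. So $\Omega$ and $M_\Omega$ are bounded analytic functions of $\sqrt\zeta$ on a disk of constant radius. Their Taylor coefficients are real symmetric, and their linear terms are $\gamma\sqrt\zeta\,Q$ and $\gamma\sqrt\zeta\,P$. For small $\zeta\in\C^+$,
\[\Im\Omega=(\Im\sqrt\zeta)\big(\gamma Q+O(|\zeta|^{1/2})\big)>0.\]
Hence $\Im M_\Omega=M_\Omega^*(\Im\Omega)M_\Omega>0$, and $M_\Omega=M(z)$ by uniqueness. This proves (a).

For (b), \eqref{eq:zeta} and Cauchy's estimates give $\partial_u\zeta(0,V)=O(\|V\|)$ and $\partial_u^2\zeta=-2\sigma+O(|u|+\|V\|)$. So $u\mapsto\zeta(u,V)$ has a real critical point of size $O(\|V\|)$, with critical value $\av{PV}+O(\|V\|^2)$. At this point $M_\Omega=M_*+O(\|V\|)$ and $\partial_u\Omega=Q+O(\|V\|)$. Equation \eqref{eq:Omega} is equivalent to $\Omega=\zeta-V+\cS[M_\Omega-M_*]$. Differentiating it gives $\partial_u\Omega=\cS[M_\Omega(\partial_u\Omega)M_\Omega]$, so a multiple of $\partial_u\Omega$ is the required fixed point. The inequalities of Definition \ref{def:regular} persist with $\tau/2$ under these small perturbations. The index is unchanged because $M_{t\Omega}$ is invertible for $t\in[0,1]$.
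\end{proof}

The next lemma is an analogue of the band rigidity of \cite{AEKS20}.

\begin{lemma}\label{lem:index}
If $H$ is Gaussian, then with overwhelming probability it has exactly $j_*$ eigenvalues above $E=E_*+\delta$.
\end{lemma}
\begin{proof}
We use the following consequence of \cite[Theorem 2.10]{BBvH23}. For a Gaussian matrix satisfying Assumption \ref{as:cov}, with any mean, the spectrum is within $CN^{-1/4}(\log N)^{3/4}$ of the spectrum of its free model with overwhelming probability. The latter spectrum is $\supp(\mu_0)$. In particular $\|W\|\leq C$ with overwhelming probability.

Let $M=M(E)$. On $[E_*,E]$ the solution is continuous, real symmetric and invertible, so $n_+(M)=j_*$. Consider the path
\[H_t=A-E-(1-t)\cS[M]+\sqrt t\,W,\qquad H_0=M^{-1},\quad H_1=H-E.\]
The matrix $M$ solves the Dyson equation of $H_t$ at the point 0. We show that this point is at distance at least $c$ from the support of the law of $H_t$.

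Let $\cF_E[X]=\cS[MXM]$ and $U=\Id+\cS[\partial_zM(E)]$. Then $0\leq U\leq C$ and $U=\Id+\cF_E[U]$, so $\sum_j\cF_E^j[\Id]\leq U$. A completely positive map attains its norm at $\Id$. Hence $\|(1-t\cF_E)^{-1}\|\leq C$ and $(1-t\cF_E)^{-1}[\Id]\geq\Id$. As in \eqref{eq:Omega}, the matrix $(M^{-1}-\Omega)^{-1}$ solves the Dyson equation of $H_t$ at $\zeta$ if
\[(1-t\cF_E)\Omega=\zeta+t\cS[M\Omega M\Omega(M^{-1}-\Omega)^{-1}].\]
For $|\zeta|\leq c$ this has an analytic solution, which is real symmetric for real $\zeta$. It satisfies $\Im\Omega\geq\frac12\Im\zeta$ for $\zeta\in\C^+$, so it gives the solution with positive imaginary part. Thus the law of $H_t$ has no mass in $(-c,c)$.

Apply the cited theorem on a fine grid of times $t$, and use $\|W\|\leq C$ between grid points. With overwhelming probability $H_t$ is invertible for all $t$, and so $n_+(H_1)=n_+(H_0)=j_*$.
\end{proof}

\begin{lemma}\label{lem:irreducible}
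Let $M_*$ be real symmetric with $\|M_*\|\leq C$, and let $Q\geq0$ satisfy $\cF[Q]=Q$ and $\av P=1$. Suppose that
\begin{equation}\label{eq:doeblin}
\cF[X]+\cF^2[X]\geq c\av{M_*XM_*}-C\|X\|/N\qquad\text{for all }X\geq0.
\end{equation}
Then for large $N$, conditions (b) and (c) of Definition \ref{def:regular} hold with a constant $\tau>0$.
\end{lemma}
\begin{proof}
We have $Q\leq C$, and taking $X=Q$ in \eqref{eq:doeblin} gives $Q\geq c$. It suffices to prove (c) for Hermitian $X$. Let $a$ and $b$ be the largest and smallest eigenvalues of $Q^{-1/2}XQ^{-1/2}$. Since $\av{PX}=0$, we have $b\leq0\leq a$, so $\|X\|\leq C(a-b)$.

The matrices $aQ-X$ and $X-bQ$ are positive semidefinite and singular, and their sum is $(a-b)Q$. One of them, $X_0$, satisfies $\av{M_*X_0M_*}\geq(a-b)/2$. Also $\|X_0-\cF[X_0]\|=\|X-\cF[X]\|$. So \eqref{eq:doeblin} gives
\[2X_0\geq(c/2-C/N)(a-b)-C\|X-\cF[X]\|.\]
The right side cannot be positive, because $X_0$ is singular. This proves (c).
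\end{proof}

\section{Covariance estimators and mixed models}\label{app:cov}

By Assumption \ref{as:Y}, for $X\geq0$ both $\Phi[X]$ and $\Phi^*[X]$ lie between $cp^{-1}\Tr X$ and $Cp^{-1}\Tr X$. Consider a normalized fixed point as in Definition \ref{def:covregular}, with $\|\Pi\|,\|\Theta\|\leq C$, and let $P_2=\Theta Q_2\Theta$. Then $Q_2\asymp\Id$ and $Q_1\asymp p^{-1}\Tr P_2\leq C$. The normalization gives $p\leq\|Q_1\|\Tr\Pi^2$. It follows that
\begin{equation}\label{eq:blocks}
Q_1,Q_2\asymp\Id,\qquad\Tr P_2\asymp\Tr\Pi^2\asymp\Tr\Theta^2\asymp p.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:cov}]
Let $N=p+n$, let $J_1,J_2$ be the projections onto the two blocks, and set
\[H=\begin{pmatrix}-E_*&Y'\\Y&-B^{-1}\end{pmatrix},\qquad M_*=\diag(\Pi,\Theta),\qquad Q=a\diag(Q_1,Q_2).\]
Choose $a$ so that $\av P=1$. Then $a\asymp1$ by \eqref{eq:blocks}. Assumptions \ref{as:cov} and \ref{as:xi} hold for $H$. The matrix $M_*$ solves \eqref{eq:MDE} at $z=0$, we have $\cF[Q]=Q$, and $\sigma=a^3(p/N)\hat\sigma$.

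The covariance of $Y$ dominates that of a matrix with independent entries of variance $1/(C_0p)$. So for $X\geq0$,
\[\cS[X]\geq\frac1{C_0p}\begin{pmatrix}\Tr X_{22}&X_{21}'\\X_{12}'&\Tr X_{11}\end{pmatrix}\geq c\av{J_2X}J_1+c\av{J_1X}J_2-\frac{C\|X\|}N.\]
By \eqref{eq:blocks}, $\av{J_1M_*^2},\av{J_2M_*^2}\geq c$. Applying the last display twice therefore gives \eqref{eq:doeblin}. By Lemma \ref{lem:irreducible}, 0 is a regular right edge of $H$, with index $j_*=\hat\jmath+n_+(-B)$. The matrices $A_k$ are block off-diagonal, while $M_*$ and $P$ are block diagonal. Hence $\av{P\cE}=0$.

By the Schur complement and Sylvester's law of inertia, $n_+(H-tJ_1)=n_+(\hSigma-E_*-t)+n_+(-B)$. Thus
\[\lambda_{\hat\jmath+i}(\hSigma)\leq E_*+t_i\quad\Longleftrightarrow\quad\lambda_{j_*+i}(H-t_iJ_1)+t_i\av{PJ_1}\leq t_i\av{PJ_1}.\]
Since $\av{PJ_1}=ap/N$, we have $(\gamma N)^{2/3}\av{PJ_1}=(\hat\gamma p)^{2/3}$. Apply Theorem \ref{thm:main} with $V_i=-t_iJ_1$, where $(\hat\gamma p)^{2/3}t_i$ is fixed.
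\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rightmost}]
Write $M=\diag(\Pi,\Theta)$ for the solution at $z\in(E_+,\infty)$, and $\cF_z$ for the map \eqref{eq:linearized} acting on block diagonal matrices. Differentiating \eqref{eq:system} gives
\[\partial_zM=M\Big(\sum_{j\geq0}\cF_z^j[J_1]\Big)M\geq MJ_1M.\]
So $\Pi$ and $\Theta$ increase in $z$. They are invertible, so $\Pi<0$ and $n_+(\Theta)=n_+(-B)$ throughout. The positive matrix $-\Pi^{-1}$ has derivative at least $\Id$, which shows that $E_+>-\infty$.

(a) By monotonicity and boundedness, the solution extends continuously to $E_+$, with the same inertia. The spectral radius of \eqref{eq:linearized} there is 1, as otherwise the implicit function theorem would enlarge the interval. The Perron-Frobenius theorem for the cone of semidefinite matrices gives a nonzero fixed point $Q_1,Q_2\geq0$. Necessarily $Q_1\neq0$, so we may normalize it, and \eqref{eq:blocks} holds. The index is 0. It remains to show that $\hat\sigma\leq-c$.

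Let $S=-\Pi>0$, $F=\Phi[S]>0$, and $\tilde B=F^{1/2}BF^{1/2}$. Since $\Theta=(F-B^{-1})^{-1}$ exists on $[E_+,\infty)$, the number 1 is never an eigenvalue of $\tilde B$. Since $\tilde B\to0$ as $z\to\infty$, we have $0<\Id-\tilde B\leq C$ at $E_+$. Hence
\[F^{-1}-\Theta=F^{-1/2}(\Id-\tilde B)^{-1}F^{-1/2}\geq c.\]
Apply the completely positive map $\Phi$ to the blocks of
\[\begin{pmatrix}S&SQ_1S\\SQ_1S&SQ_1SQ_1S\end{pmatrix}\geq0\]
and take a Schur complement. This gives $\Phi[SQ_1SQ_1S]\geq Q_2F^{-1}Q_2$. Using $Q_1=\Phi^*[P_2]$ and \eqref{eq:blocks},
\[-p\hat\sigma=\Tr\big(\Phi[SQ_1SQ_1S]P_2\big)-\Tr(Q_2\Theta Q_2P_2)\geq\Tr\big(Q_2(F^{-1}-\Theta)Q_2P_2\big)\geq cp.\]

(b) For $z$ above a large constant $C_1$, the contraction principle gives $\Pi=-z^{-1}+O(z^{-2})$ and $\|\Theta\|\leq C$. Let $z\in(E_+,C_1]$. Monotonicity gives $\Pi\leq-c$ and $\Theta\leq-B$. By (i), both $\Tr\Pi^2$ and $\Tr\Theta^2$ are then at least $cp$. On the other hand,
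\[\cF_z^2[J_1]\geq cp^{-2}(\Tr\Pi^2)(\Tr\Theta^2)J_1,\]
and $\cF_z$ has spectral radius less than 1. So both traces are at most $Cp$.

The matrix $\Theta$ is a scalar on each subspace in (i), and hence $\|\Theta\|\leq C$. Therefore $-\Pi^{-1}=z-\sum_rb_r\Sigma_r$ with $|b_r|\leq C$. The smallest eigenvalue of this matrix is $1/\|\Pi\|$. If $\|\Pi\|\geq1$, apply (ii) with $\eps=\max(1/\|\Pi\|,\eps_p)$. It shows that $-\Pi^{-1}$ has at least $c\eps^ap$ eigenvalues in $(0,C\eps]$, so $\Tr\Pi^2\geq c\eps^{a-2}p$. Since $a<2$, this forces $\eps\geq c$. Thus $\|\Pi\|\leq C$ for large $p$.
\end{proof}

\end{document}
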